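# Covering random polytopes and floating bodies: Sudakov minoration for log-concave measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be an even log-concave probability measure on $\mathbb R^n$ and let $K$ be a symmetric convex body. We show that some convex set of measure at least $1-\varepsilon$ is covered by $2/(\varepsilon\mu(K))$ translates of $9K$. This gives dimension-free covering bounds for random polytopes and polars of floating bodies, and it proves the generalized dual Sudakov conjecture of Latała and Mendelson–Milman–Paouris. We then prove the primal Sudakov conjecture up to a factor $\log\log p$. When moments grow regularly, we remove this factor and prove the majorizing measure theorem. No independence or unconditionality is assumed.

## 1. Introduction

Throughout, $X$ is a random vector in $\mathbb R^n$ whose law $\mu$ has an even log-concave density. For $p\ge1$ and $T\subset\mathbb R^n$, put
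$$\|t\|_p=(\mathbb E|\langle t,X\rangle|^p)^{1/p},\qquad B_p=\{t:\|t\|_p\le1\},\qquad Z_p=B_p^\circ,\qquad w(T)=\mathbb E\sup_{t\in T}\langle t,X\rangle .$$
We write $\mathcal N(A,B)$ for the least number of translates of $B$ that cover $A$. The letters $C,C_0,C_1$ denote absolute constants.

Guédon, Krahmer, Kümmerle, Mendelson and Rauhut [GKKMR] showed that, for $N\gtrsim n$, the random polytope $\operatorname{absconv}(X_1,\dots,X_N)$ typically contains half the polar of the floating body
$$K_p(X)=\{t:\mathbb P(\langle t,X\rangle\ge1)\le e^{-p}\},\qquad p\asymp\log(eN/n).$$
For log-concave $X$, this floating body is comparable to $B_p$, and its polar to $Z_p$. Latała [L14] and, independently, Mendelson, Milman and Paouris [MMP] conjectured how these canonical bodies compare with an arbitrary norm.

**(D) Dual Sudakov conjecture.** For every symmetric convex body $K$ and every $p\ge1$,
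$$\mathcal N(Z_p,\ C\,\mathbb E\|X\|_K\cdot K)\le e^{Cp}.$$

**(P) Primal Sudakov conjecture.** If $|T|\ge e^p$ and $\|t-t'\|_p\ge a$ for all distinct $t,t'\in T$, then $w(T)\ge a/C$.

The motivation stated in [MMP] is to extend Talagrand's majorizing measure theorem [T] to general log-concave measures. The two conjectures are not formally equivalent, and a counterexample to the duality conjecture for metric entropy has been announced [O].

### Previous results

- Conjecture (D) was proved in [MMP] for $p\ge n$ and for ellipsoids. For cubes it was proved up to factors logarithmic in $n$. Their estimates for more general bodies depend on the dimension.
- Conjecture (P) was known for product measures [T, L97]. It was also known for densities depending on an $\ell_r$ norm, and for $p\ge2n\log(e+n)$ [L14]. For arbitrary $\mu$ and $p$, [L14] requires $|T|\ge e^{e^p}$. A proof for unconditional measures was recently proposed in [BMM].
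- Two-sided chaining bounds were known for independent coordinates [T, L97, LT, HWW]. Pathak and Zhivotovskiy [PZ] obtained the Gaussian lower bound for laws whose translates have quadratically bounded relative entropy.
- Zhang [Z] recently proved the related comparison of weak and strong moments.

### New results

**Theorem 1.** Let $K$ be a symmetric convex body and $0<\varepsilon<1$. There is a symmetric convex body $H$ such that
$$\mu(H)\ge1-\varepsilon,\qquad \mathcal N(H,9K)\le\frac{2}{\varepsilon\,\mu(K)} .$$

The essential point is that $H$ is convex.

**Corollary 2.** Let $K$ be any symmetric convex body and $m_K=\mathbb E\|X\|_K$.

1. If $X_1,\dots,X_N$ are copies of $X$ and $0<\delta<1$, then with probability at least $1-\delta$,
$$\mathcal N(\operatorname{absconv}(X_1,\dots,X_N),\,18m_KK)\le4N/\delta .$$
2. For $p\ge1$, we have $\mathcal N(K_p(X)^\circ,18m_KK)\le4e^p$.
3. For $p\ge1$, we have $\mathcal N(Z_p,36m_KK)\le4e^{4p}$. **Thus conjecture (D) holds.**

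For $\beta>1$, call $\mu$ *$\beta$-regular* if $\|t\|_{\beta q}\ge2\|t\|_q$ for all $t$ and all $q\ge1$. This is the multidimensional form of the growth condition used for product measures in [LT].

**Theorem 3.** Let $p\ge1$. Let $T$ be finite, with $|T|\ge e^p$ and $\|t-t'\|_p\ge a$ for distinct $t,t'\in T$. Then
$$w(T)\ge\frac{a}{C\log\log(p+e^e)} .$$
If $\mu$ is $\beta$-regular, then $w(T)\ge a/C_\beta$, where $C_\beta$ depends only on $\beta$.

I do not know whether the factor $\log\log p$ can be removed for non-regular measures. This is what remains open of (P).

Define the chaining functional
$$\gamma(T)=\inf\ \max_{t\in T}\ \sum_{j\ge0}\ \min_{t'\in T_j}\|t-t'\|_{2^j},$$
where the infimum is over subsets $T_j\subset T$ with $|T_0|=1$ and $|T_j|\le2^{2^j}$.

**Theorem 4 (majorizing measure theorem).** If $\mu$ is $\beta$-regular, then every finite $T\subset\mathbb R^n$ satisfies
$$C_\beta^{-1}\gamma(T)\le w(T)\le C\gamma(T).$$
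Moreover, if a random vector $X'$ satisfies $(\mathbb E|\langle t,X'\rangle|^q)^{1/q}\le\|t\|_q$ for all $t$ and $q\ge1$, then $\mathbb E\|X'\|\le C_\beta\,\mathbb E\|X\|$ for every norm.

The first assertion needs some regularity. For the uniform measure on $[-1,1]^n$ and $T$ the standard basis, $w(T)\le1$, while $\gamma(T)\to\infty$ as $n\to\infty$.

### Tools and credit

We use Prékopa's theorem and the basic facts about relative entropy $D$ and mutual information $I$: the chain rule, data processing, and the inequalities of Pinsker and Fano. We also use the following two results.

**Moment comparison** ([LW, Proposition 3.8]; see [MMP, Section 2]). For $1\le p\le q$,
$$\|t\|_p\le\|t\|_q\le(q/p)\|t\|_p. \tag{1}$$

**Displacement convexity** ([AGS, Theorem 9.4.10]). Let $\nu_0,\nu_1$ be probability measures with bounded densities with respect to $\mu$, and let $0<\theta<1$. They have a coupling $(X_0,X_1)$ for which the law $\nu_\theta$ of $(1-\theta)X_0+\theta X_1$ satisfies
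$$D(\nu_\theta\|\mu)\le(1-\theta)D(\nu_0\|\mu)+\theta D(\nu_1\|\mu). \tag{2}$$

Several ideas come from earlier work.

- Lemma 5 is related to the Gaussian rotation argument of [SSZ].
- Packing translates of large measure is Talagrand's approach to the Gaussian dual Sudakov inequality.
- Lemma 7 adapts Zhang's combination of (2) with posterior resampling [Z]. See also the Bayesian arguments of [LZ]. Its separation step is in the spirit of convexified entropy duality [AMST].
- Step 2 of Lemma 8 uses the chain rule as in the familiar pinning argument.

## 2. The covering theorem

**Lemma 5.** Let $X_1,X_2$ be independent copies of $X$. For closed symmetric convex sets $K,L$ and any Borel set $A$,
$$\mathbb P(X_1\in K,\ X_2\in L,\ X_1+X_2\in A)\le\mathbb P\big(X_1-X_2\in2(K\cap L),\ X_1+X_2\in A\big).$$

*Proof.* Let $\varphi$ be the density of $\mu$. Given $X_1+X_2=y$, the law $\mu^y$ of $X_1-X_2$ has density proportional to
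$$d\mapsto\varphi\big(\tfrac{y+d}2\big)\,\varphi\big(\tfrac{y-d}2\big).$$
This function is even and log-concave.

The event $\{X_1\in K,X_2\in L\}$ says that $X_1-X_2$ belongs to the convex set $F=(2K-y)\cap(y-2L)$. Since $\frac12(F-F)\subset2(K\cap L)$,
$$\mu^y(2(K\cap L))\ge\sqrt{\mu^y(F)\mu^y(-F)}=\mu^y(F).$$
Integrate over $y\in A$. ∎

Taking $A=\mathbb R^n$ and applying Anderson's inequality gives a correlation inequality for every even log-concave measure:
$$\mu(K)\mu(L)\le\mu(2(K\cap L)).$$

*Proof of Theorem 1.* Put $\eta=\varepsilon\mu(K)/2$, and define
$$U=\{u:\mu(u+2K)\ge\eta\},\qquad H=2U+K.$$
The function $u\mapsto\mu(u+2K)$ is even, continuous and log-concave, and it vanishes at infinity. Hence $U$ is a compact symmetric convex set containing $0$.

For $i=1,2$, conditioning on $X_i$ gives
$$\mathbb P(X_1-X_2\in2K,\ X_i\notin U)\le\eta .$$
If $X_1+X_2\notin2U$, then one of $X_1,X_2$ lies outside $U$, by convexity. Also, $X_1\in K$ and $X_2\notin H$ together imply $X_1+X_2\notin2U$. Lemma 5 with $L=\mathbb R^n$ therefore gives
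$$\mu(K)\mu(H^c)\le\mathbb P(X_1\in K,\ X_1+X_2\notin2U)\le2\eta .$$
Thus $\mu(H^c)\le\varepsilon$.

Choose a maximal family of points $u_i\in U$ for which the sets $u_i+2K$ are disjoint. It has at most $1/\eta$ members. By maximality, $U\subset\bigcup_i(u_i+4K)$, so $H\subset\bigcup_i(2u_i+9K)$. ∎

**Lemma 6.** Let $q\ge1$ and take $\varepsilon=e^{-4q}$ in the construction above. Then $Z_q\subset2H$. If $\mu(K)\ge1/2$, then also
$$\mu(u/4+3K)\ge e^{-6q}\qquad\text{for every }u\in Z_q. \tag{3}$$

*Proof.* The Paley–Zygmund inequality, symmetry and (1) give, for $t\neq0$,
$$\mathbb P\big(\langle t,X\rangle\ge\tfrac12\|t\|_q\big)\ge\tfrac12(1-2^{-q})^2\Big(\frac{\|t\|_q}{\|t\|_{2q}}\Big)^{2q}\ge\tfrac18\,4^{-q}>\varepsilon .$$
Each of these half-spaces therefore meets $H$. Comparing support functions yields $Z_q\subset2H=4U+2K$.

Consequently, $u/4+3K$ contains $v+2K$ for some $v\in U$. Its measure is at least $e^{-4q}/4\ge e^{-6q}$. ∎

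*Proof of Corollary 2.* Apply Theorem 1 to $2m_KK$, which has measure at least $1/2$.

For (1), take $\varepsilon=\delta/N$. With probability at least $1-\delta$, all the $X_i$ lie in $H$, and then so does their absolute convex hull.

For (2), take $\varepsilon=e^{-p}$. If $t\in H^\circ$, then $\mathbb P(\langle t,X\rangle\ge1)\le\varepsilon$, since hyperplanes are null sets. Thus $H^\circ\subset K_p(X)$, and so $K_p(X)^\circ\subset H$.

For (3), use Lemma 6. ∎

## 3. Estimating a point with little information

The proof of Theorem 3 alternates two steps.

1. Suppose $T$ has small width under a measure of small relative entropy. Then a random point of $T$ has an almost unbiased estimator that uses little information (Lemma 7).
2. Such estimators produce a new measure with still smaller entropy and width (Lemma 8).

The improvement is doubly exponential, so $O(\log\log p)$ rounds suffice.

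### Setup

Fix a finite set $T$ and a number $s>4w(T)$. We have $\mathbb E\max_{t,t'\in T}\langle t-t',X\rangle=2w(T)$. By Markov's inequality and intersection with a large ball, there is a symmetric convex body $K$ such that
$$\mu(K)\ge\tfrac12,\qquad |\langle t-t',x\rangle|\le s\quad\text{for }t,t'\in\operatorname{conv}T,\ x\in K. \tag{4}$$
By (1), we also have
$$\|t-t'\|_q\le2q\,w(T)\qquad\text{for }t,t'\in\operatorname{conv}T. \tag{5}$$

A probability measure is *admissible* if it has bounded density with respect to $\mu$. A *state* is a pair $(\pi,f)$, where $\pi$ is a probability measure on $T$ and $f:T\to\operatorname{conv}T$. We write $\omega$ for a random point with law $\pi$, and $\mathbb E[f|Y]$ for $\mathbb E[f(\omega)|Y]$.

For random vectors, let $\operatorname{Cov}(A,B)=\mathbb E\langle A-\mathbb EA,B\rangle$. For admissible $\sigma$, define the *width*
$$W(\pi,f,\sigma)=\max\{\operatorname{Cov}(f(\omega),\xi):\ \omega\sim\pi,\ \xi\sim\sigma\}.$$
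The maximum is over all couplings, and it is attained by weak compactness. Always $W\ge0$, and $W(\pi,f,\mu)\le w(T)$.

An *observation* is a finitely valued random variable $Y$ jointly distributed with $\omega$. Its *price* is $I(\omega;Y)$, and $\pi_Y$ is the conditional law of $\omega$. If observations are made successively, each chosen according to the previous outcomes, their expected prices add by the chain rule.

Suppose $Y$ is also jointly distributed with $\xi\sim\sigma$, with conditional laws $\sigma_Y$. These laws are admissible. Coupling $\pi_Y$ and $\sigma_Y$ optimally for each value of $Y$ gives
$$W(\pi,f,\sigma)\ge\operatorname{Cov}(\mathbb E[f|Y],\mathbb E[\xi|Y])+\mathbb E\,W(\pi_Y,f,\sigma_Y). \tag{6}$$

Define the *smoothing* of $f$ by $Y$ as
$$f^Y(t)=\mathbb E\big[\,\mathbb E[f|Y]\ \big|\ \omega=t\big],$$
with $f^Y=f$ off the support of $\pi$. It takes values in $\operatorname{conv}T$. If $\xi$ and $Y$ are conditionally independent given $\omega$, then
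$$\operatorname{Cov}(f^Y(\omega),\xi)=\operatorname{Cov}(\mathbb E[f|Y],\mathbb E[\xi|Y]). \tag{7}$$

Neither observing nor smoothing increases the width:
$$\mathbb E\,W(\pi_Y,f,\sigma)\le W(\pi,f,\sigma),\qquad W(\pi,f^Y,\sigma)\le W(\pi,f,\sigma). \tag{8}$$
The first inequality is (6) with $\xi$ independent of $Y$. The second follows from (7) and (6).

For the next two lemmas, fix an admissible measure $\nu$ and numbers $q\ge1$ and $0<\theta<1$. Put
$$J=D(\nu\|\mu)+6\theta q.$$

**Lemma 7 (almost unbiased estimation).** Every state $(\pi,f)$ has an observation $Y$ of price at most $J$ such that
$$\int\|f-f^Y\|_q\,d\pi\le\frac4\theta W(\pi,f,\nu)+13s.$$

*Proof.* The set $\mathcal G=\{f^Y:I(\omega;Y)\le J\}$ is convex. Indeed, one may choose between two observations by an independent coin and record the coin.

By Hahn–Banach, the distance from $f$ to $\mathcal G$ in the norm $\int\|\cdot\|_q\,d\pi$ equals
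$$\max_{u:T\to Z_q}\ \inf_{I(\omega;Y)\le J}\ \mathbb E\langle f(\omega)-\mathbb E[f|Y],u(\omega)\rangle .$$
It suffices to bound this by $4W(\pi,f,\nu)/\theta+12s$.

Fix $u$. Let $\mu_t$ be $\mu$ conditioned on $u(t)/4+3K$. By (3), $D(\mu_t\|\mu)\le6q$. Given $\omega=t$, couple $X_0\sim\nu$ and $X_1\sim\mu_t$ as in (2), and set
$$Z=(1-\theta)X_0+\theta X_1.$$
Then $X_0$ is independent of $\omega$, and
$$I(\omega;Z)\le\mathbb E\,D(\operatorname{law}(Z|\omega)\,\|\,\mu)\le J.$$

Put $h=f(\omega)-\mathbb E[f|Z]$. Since $\mathbb E\langle h,Z\rangle=0$,
$$\theta\,\mathbb E\langle h,X_1\rangle=-(1-\theta)\mathbb E\langle h,X_0\rangle=(1-\theta)\operatorname{Cov}(\mathbb E[f|Z],X_0).$$
Draw $\omega'$ from the conditional law of $\omega$ given $Z$, conditionally independently of $X_0$. Then $\omega'\sim\pi$, and the last covariance equals $\operatorname{Cov}(f(\omega'),X_0)\le W(\pi,f,\nu)$.

By (4), $|\langle h,X_1-u(\omega)/4\rangle|\le3s$. Hence
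$$\mathbb E\langle h,u(\omega)\rangle\le4W(\pi,f,\nu)/\theta+12s .$$

Finally, discretize $Z$ along increasing finite partitions that generate the Borel sets. The resulting observations have price at most $J$. Their conditional expectations converge to $\mathbb E[f|Z]$ by bounded martingale convergence. ∎

**Lemma 8 (contraction).** Let $(\pi,f)$ be a state, $\sigma$ an admissible measure and $m\ge1$ an integer. There are an observation $Y$, a map $f':T\to\operatorname{conv}T$ and an admissible measure $\sigma'$, with $f'$ and $\sigma'$ depending on $Y$, such that:

- (a) $I(\omega;Y)\le2m^2J$;
- (b) $\mathbb E\|f(\omega)-f'(\omega)\|_q\le8W(\pi,f,\nu)/\theta+26s$;
- (c) $\mathbb E\,W(\pi_Y,f',\nu)\le W(\pi,f,\nu)$;
- (d) $\mathbb E\,D(\sigma'\|\mu)\le D(\sigma\|\mu)+J/m$;
- (e) $\mathbb E\,W(\pi_Y,f',\sigma')\le2W(\pi,f,\sigma)/m$.

*Proof.* **Step 1: remove the correlations that need little information.** Define
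$$G(\pi,\sigma)=\sup\operatorname{Cov}(\mathbb E[f|V],\mathbb E[\xi|V]).$$
The supremum is over finitely valued $V$, jointly distributed with $\omega\sim\pi$ and $\xi\sim\sigma$, such that
$$I(\omega;V)\le J,\qquad I(\xi;V)\le J/m^2.$$
Choose $V$ attaining at least half the supremum, and replace $(\pi,\sigma)$ by $(\pi_V,\sigma_V)$. Repeat on each outcome, for $m$ rounds in all.

By (6), each round lowers the expected width by at least half the current expected value of $G$. Widths are nonnegative. So, after some deterministic number of rounds smaller than $m$, the current random pair $(\bar\pi,\bar\sigma)$ satisfies
$$\mathbb E\,G(\bar\pi,\bar\sigma)\le2W(\pi,f,\sigma)/m. \tag{9}$$
Stop there. The price paid is at most $mJ$.

Since $\mathbb E\,D(\sigma_V\|\mu)=D(\sigma\|\mu)+I(\xi;V)$, the choice $\sigma'=\bar\sigma$ satisfies (d).

**Step 2: smooth twice.** Work conditionally on the outcome of Step 1, so that $\omega\sim\bar\pi$. Apply Lemma 7 to $(\bar\pi,f)$ to obtain an observation $V$, and put $g=f^V$. We will not reveal $V$.

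Set $\pi_0=\bar\pi$. For $i=1,\dots,m^2$, given $Y_{<i}$, apply Lemma 7 to $(\pi_{i-1},g)$ to obtain $Y_i$. Let $g_i$ be the corresponding smoothing of $g$, and let $\pi_i$ be the law of $\omega$ given $Y_{\le i}$. Note that $g_i$ depends only on $Y_{<i}$.

Make $V$ and the sequence $(Y_i)$ conditionally independent given $\omega$. Then
$$\sum_{i=1}^{m^2}I(V;Y_i\,|\,Y_{<i})\le I(V;\omega)\le J.$$
Fix an index $i$ whose term is at most $J/m^2$. Reveal $Y_{<i}$ and put $f'=g_i$.

The total price is at most $(m+m^2)J$, which proves (a). Property (c) follows from (8). By Lemma 7 and (8), each of the two smoothings has expected error at most $4W(\pi,f,\nu)/\theta+13s$ after averaging over all outcomes. This proves (b).

**Step 3: bound the new width.** Continue to condition on Step 1. For each value of $Y_{<i}$, apply (7) to an optimal coupling for $W(\pi_{i-1},g_i,\bar\sigma)$. This gives a conditional joint law of $(Y_i,\xi)$, with $\xi\sim\bar\sigma$, for which
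$$\operatorname{Cov}\big(\mathbb E[g|Y_{\le i}],\,\xi\ \big|\ Y_{<i}\big)=W(\pi_{i-1},g_i,\bar\sigma).$$

Now draw $\xi$ from $Y_{\le i}$ according to this law, conditionally independently of $(\omega,V)$. Then $\xi$ is independent of $Y_{<i}$. Also, $\xi$ and $V$ are conditionally independent given $\omega$. Using (7) again,
$$\mathbb E\,W(\pi_{i-1},g_i,\bar\sigma)=\operatorname{Cov}(g(\omega),\xi)=\operatorname{Cov}(\mathbb E[f|V],\mathbb E[\xi|V]).$$

We have $I(\omega;V)\le J$. Independence of $\xi$ and $Y_{<i}$, followed by data processing, gives
$$I(V;\xi)\le I(V;\xi\,|\,Y_{<i})\le I(V;Y_i\,|\,Y_{<i})\le J/m^2.$$
The last covariance is therefore at most $G(\bar\pi,\bar\sigma)$. Averaging over Step 1 and using (9) proves (e). ∎

## 4. Sudakov minoration

For $R\ge1$, put
$$\kappa(R)=\sup_{q\ge1,\ t\ne0}\frac{\|t\|_q}{\|t\|_{Rq}}\le1 .$$
If $\mu$ is $\beta$-regular, then $\kappa(R)\le2^{-\lfloor\log_\beta R\rfloor}$.

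**Proposition 9.** There is an absolute constant $C_0\ge1$ with the following property. Let $p\ge1$ and $M\ge2$. Put $M_i=M^{(4/3)^i}$, and let $\ell\ge0$ be the first index with $M_\ell\ge p^3$.

Let $T$ be finite and $a$-separated in $\|\cdot\|_p$, with $|T|\ge e^{C_0p}$. Let $\pi$ be uniform on $T$, and let $s>4w(T)$. Suppose some admissible $\nu$ satisfies
$$D(\nu\|\mu)\le pM^{-3},\qquad W(\pi,\mathrm{id},\nu)\le sM^{-4}.$$
Then
$$a\le816\,s\sum_{i=0}^{\ell}\kappa(M_i).$$

*Proof.* By successive observations of $\omega\sim\pi$, we construct random triples $(\pi_i,f_i,\nu_i)$. Here $\pi_i$ is the current conditional law of $\omega$, and
$$\mathbb E\,D(\nu_i\|\mu)\le pM_i^{-3},\qquad\mathbb E\,W(\pi_i,f_i,\nu_i)\le sM_i^{-4}. \tag{10}$$
Start with $(\pi,\mathrm{id},\nu)$.

At stage $i$, use Lemmas 7 and 8 with the measure $\nu_i$ and the parameters
$$q=pM_i,\qquad\theta=M_i^{-4}.$$
The quantity $J$ is now random, and $\mathbb EJ\le7pM_i^{-3}$.

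**Stages $i<\ell$.** Put $m=\lceil42M_i\rceil$. Apply Lemma 8 six times in succession. Keep $\nu_i$ fixed, start from $\sigma=\mu$, and use each output state and measure $\sigma'$ as the next input. Call the final output $(\pi_{i+1},f_{i+1},\nu_{i+1})$.

By (d),
$$\mathbb E\,D(\nu_{i+1}\|\mu)\le6\,\mathbb EJ/m\le pM_i^{-4}=pM_{i+1}^{-3}.$$
By (e), and because $W(\pi_i,f_i,\mu)\le s$,
$$\mathbb E\,W(\pi_{i+1},f_{i+1},\nu_{i+1})\le(2/m)^6s\le sM_{i+1}^{-4}.$$
Thus (10) is preserved.

By (c), the expected width with respect to $\nu_i$ remains at most $\theta s$ during all six applications. So (b) gives
$$\mathbb E\|f_i(\omega)-f_{i+1}(\omega)\|_{pM_i}\le6(8+26)s=204s. \tag{11}$$

By (a), the price of the stage is at most $12m^2\,\mathbb EJ\le Cp/M_i$. The sum $\sum_i1/M_i$ is bounded by an absolute constant. Hence the record $Y$ of all observations satisfies
$$I(\omega;Y)\le Cp. \tag{12}$$

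**Stage $\ell$.** Put $z=\int f_\ell\,d\pi_\ell$, which is a function of $Y$. Given $Y$, apply Lemma 7 to obtain $V$ and $g=f_\ell^V$. By (10),
$$\mathbb E\|f_\ell(\omega)-g(\omega)\|_{pM_\ell}\le17s.$$

By (5), the diameter of $\operatorname{conv}T$ in this norm is at most $pM_\ell s/2$. Jensen's and Pinsker's inequalities give
$$\mathbb E\|g(\omega)-z\|_{pM_\ell}\le\mathbb E\big\|\mathbb E[f_\ell|Y,V]-z\big\|_{pM_\ell}\le\frac{pM_\ell s}{2}\sqrt{\frac{\mathbb EJ}{2}}\le s\sqrt{\frac{p^3}{M_\ell}}\le s.$$
Combining these bounds with (11),
$$\mathbb E\|\omega-z\|_p\le204\,s\sum_{i=0}^\ell\kappa(M_i).$$

Suppose the right side were smaller than $a/4$. Then the point of $T$ nearest to $z$ would equal $\omega$ with probability greater than $1/2$. Fano's inequality would give
$$I(\omega;Y)\ge\tfrac12\log|T|-\log2.$$
This contradicts (12) if $C_0$ is large enough. ∎

*Proof of Theorem 3.* If $p<C_0$, then (5) gives $a\le2C_0w(T)$.

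Otherwise, put $p'=p/C_0$. By (1), the set $T$ is $a/C_0$-separated in $\|\cdot\|_{p'}$. Apply Proposition 9 with $p'$ in place of $p$, and with
$$M=2,\qquad\nu=\mu,\qquad s=16w(T).$$
This gives
$$a\le Cw(T)\sum_{i=0}^{\ell}\kappa\big(2^{(4/3)^i}\big).$$
The sum is at most $\ell+1\le C\log\log(p+e^e)$. If $\mu$ is $\beta$-regular, the whole infinite series is bounded in terms of $\beta$. ∎

## 5. The majorizing measure theorem

Assume that $\mu$ is $\beta$-regular. Let $T$ be finite with at least two points, and write $w=w(T)$. For a probability measure $\pi$ on $T$, define
$$r_j(t)=r_j^\pi(t)=\min\{r\ge0:\ \pi(t+rB_{2^j})\ge e^{-2^j}\}.$$
By (5), $r_j(t)\le2^{j+1}w$. If $\pi(\{t\})>0$, then $r_j(t)=0$ for all large $j$.

There are sets $S_j\subset T$ such that
$$|S_j|\le e^{2^j},\qquad\min_{t'\in S_j}\|t-t'\|_{2^j}\le2r_j(t)\quad\text{for all }t\in T. \tag{13}$$
To construct $S_j$, list the points in increasing order of $r_j$. Keep $t$ when its ball $t+r_j(t)B_{2^j}$ is disjoint from the balls of the points already kept.

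**Lemma 10.** For every $\pi$, we have $\sum_{j\ge0}\int r_j\,d\pi\le C_\beta w$.

*Proof.* **Constants.** Put $C_1=C_0+1$, and fix an integer $c$ with $2^c\ge2C_1+4$. By regularity, we can choose $M\ge2$ and then $R\ge M^3$, depending only on $\beta$, so that
$$816\cdot80\,e^{C_1}\sum_{i\ge0}\kappa\big(M^{(4/3)^i}\big)<2^{-c},\qquad16e\,\kappa(R)\le\tfrac14M^{-4}. \tag{14}$$
Choose $j_0$ such that $2^j\ge R$ and $2j+c+1\le e^{2^j}$ for all $j\ge j_0$.

For $r\ge0$, let $\rho(r)$ be the supremum of $\mathbb E\langle\omega,X\rangle$ over couplings of $\pi$ and $\mu$ satisfying $\operatorname{law}(X|\omega)\le e^r\mu$. The function $\rho$ is nondecreasing and takes values in $[0,w]$.

Fix $j\ge j_0$ and put $p=2^j$.

**Cells.** Call $t$ *good* if
$$r_{j+c}(t)>\max\{r_j(t)/2,\ 2^{-j}w\}.$$
For each good $t$, there is a unique $a=2^kw$, with $k$ an integer in $[-j,j+c]$, such that $a<r_{j+c}(t)\le2a$.

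Partition the good points into cells according to this value $a$ and a chosen nearest point of $S_j$. There are at most $e^{2p}$ cells. By (13), a cell $Q$ with parameter $a_Q$ has $\|\cdot\|_p$-diameter at most $16a_Q$.

Call $Q$ *heavy* if $\pi(Q)\ge e^{-3p}$. The other cells have total mass at most $e^{-p}$.

**Samples from a heavy cell.** Let $Q$ be heavy and $a=a_Q$. Put $N=\lceil e^{C_0p}\rceil\le e^{C_1p}$, and let $S$ be a list of $N$ independent samples from $\pi(\cdot|Q)$.

For $t\in Q$, inequality (1) gives
$$\pi(t+2^{-c}aB_p)\le\pi(t+aB_{2^cp})<e^{-2^cp}.$$
Hence $S$ is $2^{-c}a$-separated in $\|\cdot\|_p$ with probability at least $1-N^2e^{3p-2^cp}\ge1/2$. Bounding a maximum by a sum of $p$-th powers also gives
$$w(S)\le16aN^{1/p}\le16e^{C_1}a.$$

When $S$ is separated, apply Proposition 9 with $s=80e^{C_1}a$. Its conclusion would contradict (14). Therefore the uniform measure $\pi_S$ on $S$ satisfies
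$$W(\pi_S,\mathrm{id},\nu)\ge aM^{-4}\quad\text{for every admissible }\nu\text{ with }D(\nu\|\mu)\le pM^{-3}. \tag{15}$$

**Improving a coupling.** Put $r=p/R\ge1$, and take any coupling $(\omega,X)$ allowed in the definition of $\rho(r)$. Define an observation $Y$, conditionally independent of $X$ given $\omega$, as follows.

- If $\omega$ lies in a heavy cell $Q$, insert it at a uniformly random position in a list of $N-1$ fresh samples from $\pi(\cdot|Q)$. Let $Y$ be the resulting list.
- Otherwise, let $Y=\omega$.

Given $\omega\in Q$, the list consists of independent samples from $\pi(\cdot|Q)$, and $\pi_Y$ is its empirical measure. In every case, the law $\mu_Y$ of $X$ given $Y$ satisfies $\mu_Y\le e^r\mu$. In particular, $D(\mu_Y\|\mu)\le pM^{-3}$.

For each value of $Y$, replace the conditional coupling by an optimal coupling of $\pi_Y$ and $\mu_Y$. The atoms of $\pi_Y$ have mass at least $1/N$. So the new coupling satisfies
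$$\operatorname{law}(X|\omega)\le Ne^r\mu\le e^{(C_1+1)p}\mu .$$
The resulting increase in $\mathbb E\langle\omega,X\rangle$ is
$$\mathbb E\,W(\pi_Y,\mathrm{id},\mu_Y)-\mathbb E\langle\omega-\mathbb E[\omega|Y],X\rangle,$$
where the second term refers to the old coupling.

Put $A=\sum_{Q\text{ heavy}}\pi(Q)a_Q$. By (15), the first term is at least $\frac12M^{-4}A$.

For the second term, any probability measure $\sigma\le e^r\mu$ satisfies
$$\int|\langle h,x\rangle|\,d\sigma(x)\le e\|h\|_r\le e\,\kappa(R)\|h\|_p .$$
Apply this conditionally on $(\omega,Y)$. The second term is then at most $16e\,\kappa(R)A\le\frac14M^{-4}A$. We conclude that
$$A\le4M^4\big[\rho((C_1+1)2^j)-\rho(2^j/R)\big].$$

**Summation.** Split $T$ into the points that are not good, the cells that are not heavy, and the heavy cells. This gives
$$\int r_{j+c}\,d\pi\le\frac12\int r_j\,d\pi+2^{-j}w+2^{j+c+1}e^{-2^j}w+8M^4\big[\rho((C_1+1)2^j)-\rho(2^j/R)\big].$$

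Sum over $j\ge j_0$. The brackets sum to at most $\lceil\log_2((C_1+1)R)\rceil\,w$. The terms $\int r_j\,d\pi$ with $j<j_0+c$ sum to at most $2^{j_0+c+1}w$.

Thus the finite quantity $\Sigma=\sum_j\int r_j\,d\pi$ satisfies $\Sigma\le\Sigma/2+C_\beta w$, which proves the lemma. ∎

*Proof of Theorem 4.* **Lower bound.** With the constant from Lemma 10, put
$$F_t=\Big\{\pi:\ \sum_jr_j^\pi(t)\le C_\beta w\Big\},\qquad t\in T.$$
Each $r_j^\pi(t)$ is lower semicontinuous in $\pi$, so $F_t$ is closed. By Lemma 10, every $\pi$ belongs to $F_t$ for some $t$ in its support. The Knaster–Kuratowski–Mazurkiewicz lemma states that closed subsets of a simplex with this covering property have a common point.

Take $\pi\in\bigcap_tF_t$ and the corresponding sets $S_j$ from (13). Let $T_0$ be any singleton in $T$, and put $T_{j+1}=S_j$. By (1), (5) and (13),
$$\gamma(T)\le2w+4\max_{t\in T}\sum_jr_j^\pi(t)\le(2+4C_\beta)w.$$

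**Upper bound and comparison.** This is the standard chaining argument. Let $X'$ be as in the theorem, and fix sets $T_j$ for which the sums defining $\gamma(T)$ are finite. Let $t_j$ be a nearest point to $t$ in $T_j$, and put $d_j(t)=\|t-t_j\|_{2^j}$. Then $t_j=t$ for large $j$, and by (1),
$$\|t_j-t_{j-1}\|_{2^j}\le d_j(t)+2d_{j-1}(t).$$

There are at most $4^{2^j}$ pairs $(t_j,t_{j-1})$. For $u\ge8$, Markov's inequality and a union bound give
$$|\langle t-t_0,X'\rangle|\le3u\sum_jd_j(t)\qquad\text{for all }t\in T,$$
outside an event of probability at most $\sum_{j\ge1}(4/u)^{2^j}\le32/u^2$. Integrating in $u$ yields
$$\mathbb E\max_{t,t'\in T}\langle t-t',X'\rangle\le C\gamma(T).$$

Taking $X'=X$ proves the upper bound. For the comparison of norms, combine this inequality with the lower bound, and let $T$ range over finite symmetric subsets of the dual unit ball. ∎
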